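\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\ff{\mathfrak f}
\def\d{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{The pressureless Euler-Navier-Stokes system as the exponential asymptotics of the Vlasov-Navier-Stokes system}
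\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pressureless Euler-Navier-Stokes system describes the large-time dynamics of the Vlasov-Navier-Stokes system in $\R^3$ up to an exponentially small error, although the solutions in general decay only algebraically. For every $\lambda<1$, any weak solution with bounded density is approached at rate $e^{-\lambda t}$ by an exact strong solution of the hydrodynamic system. The data need not be small, regular or close to a monokinetic state. The exponent $1$ cannot be exceeded, and the bound on the density is necessary. For smooth nondegenerate solutions we reach the rate $e^{-t}$, and we show that finitely many pressureless phases reproduce the macroscopic quantities at any prescribed exponential rate. The problem has no spectral gap. In its place, we use a Carleman estimate with a weight adapted to the solution.
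\end{abstract}

\maketitle

This paper compares the large-time dynamics of two models for a cloud of particles in a viscous fluid that fills $\R^3$. The first one is the \emph{Vlasov-Navier-Stokes system}
\begin{equation*}\left\{\begin{aligned}
&f_t+v\cdot\nabla_xf+\div_v\bigl((u-v)f\bigr)=0,\\
&u_t+u\cdot\nabla u-\Delta u+\nabla P=F:=j_f-\rho_fu,\qquad \div u=0,
\end{aligned}\right.\tag{VNS}
\end{equation*}
where $f=f(t,x,v)\geq0$ is the distribution of the particles, $u=u(t,x)$ is the velocity of the fluid, $\rho_f:=\int f\,dv$ and $j_f:=\int vf\,dv$. The second one governs the distributions of the form $\sum_{\alpha=1}^N\rho^\alpha\otimes\delta_{v=w^\alpha}$:
\begin{equation*}\left\{\begin{aligned}
&\rho^\alpha_t+\div(\rho^\alpha w^\alpha)=0,\qquad
w^\alpha_t+w^\alpha\cdot\nabla w^\alpha=\wt u-w^\alpha,\\
&\wt u_t+\wt u\cdot\nabla\wt u-\Delta\wt u+\nabla\wt P=\sum_{\alpha=1}^N\rho^\alpha(w^\alpha-\wt u),\qquad\div\wt u=0.
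\end{aligned}\right.\tag{ENS$_N$}
\end{equation*}
For $N=1$ this is the \emph{pressureless Euler-Navier-Stokes system}. We then write (ENS) and drop the index $\alpha$.
\smallbreak
Global weak solutions of (VNS) go back to \cite{AB,BDGM}. For small data, it is known from the works of Han-Kwan, Moussa and Moyano \cite{HMM} on the torus, and of Han-Kwan \cite{DHK} and Danchin \cite{R-VNS} in the whole space, that the density stays bounded and that $f$ concentrates in velocity. In $\R^3$, the estimate of \cite{R-VNS} reads
$$W_1\bigl(f(t),\rho_f(t)\otimes\delta_{v=u(t)}\bigr)\leq Ct^{-5/4},$$
where $W_q$ denotes the Wasserstein distance of order $q$ on the phase space. As for (ENS), small global solutions were constructed in \cite{CJ,Lem1}, and then by Danchin \cite{R-ENS} for large and merely bounded densities. The introduction of \cite{R-ENS} contrasts the above algebraic rate with the exponential contraction of phase volumes. It suggests that $f$ should be close to a superposition of monokinetic states, and raises the problem of a rigorous link between the two systems. The problem is also on the list of open questions of \cite{R-VNS}.
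\smallbreak
Two recent works provide such a link for \emph{well-prepared} data. Lemari\'e \cite{Lem2} showed that small multiphase data which are $\eps$-close to monokinetic data generate solutions that stay $O(\eps)$-close to the corresponding solution of (ENS). Baradat, Ertzbischoff and Han-Kwan \cite{BEHK} developed a general multiphasic theory, which includes the monokinetic limit and the asymptotic stability of constant monokinetic profiles. These results leave aside the question of whether (ENS) is relevant for a \emph{general} solution of (VNS).
\medbreak
We show here that it is: friction by itself drives the solution exponentially fast onto one particular trajectory of (ENS). To state this, let us introduce the mass $M:=\int df_0$, the energy and the dissipation:
$$E:=\frac12\|u\|_{L^2}^2+\frac12\int|v|^2\,df\andf D:=\|\nabla u\|_{L^2}^2+\int|v-u|^2\,df.$$
By a \emph{weak solution} of (VNS) we mean a distributional solution on $\R_+$ such that $f$ is a narrowly continuous family of finite nonnegative measures, $\rho_f\in L^\infty_{loc}(\R_+;L^\infty)$, $u\in\cC_w(\R_+;L^2)\cap L^2(\R_+;\dot H^1)$ and
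\begin{equation}\label{eq:energy}
E(t)+\int_s^tD\,d\tau\leq E(s)<\infty\quad\hbox{for $s=0$ and a.e. $s>0$, and all $t\geq s$.}
\end{equation}
This covers the usual Leray type solutions when $f_0$ decays fast enough in $v$, see \cite{DHK}. A solution of (ENS$_N$) on $[T,\infty)$ is called \emph{regular} if
\begin{itemize}
\item $0\leq\rho^\alpha\in L^\infty(T,\infty;L^1\cap L^\infty)$;
\item $w^\alpha$ and $\wt u$ belong to $(L^1\cap L^\infty)(T,\infty;W^{1,\infty})$;
\item $\wt u\in\cC_b([T,\infty);H^1)$ and $\nabla\wt u\in L^2(T,\infty;H^1)$.
\end{itemize}
For $N=1$, this is essentially the class in which (ENS) is solved in \cite{R-ENS}.

\begin{theorem}\label{thm:1}
Let $(f,u)$ be a weak solution of (VNS) such that $u_0\in L^1\cap L^2$, $\int|v|^4\,df_0<\infty$ and
\begin{equation}\label{eq:R}
\rho_f\leq R\quad\hbox{on }\ \R_+\times\R^3\quad\hbox{for some }\ R\geq1.
\end{equation}
Then, for every $\lambda\in(0,1)$, there exist $T>0$ and a regular solution $(\rho,w,\wt u)$ of (ENS) on $[T,\infty)$, with mass $M$, such that
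\begin{equation}\label{eq:main1}
\|(u-\wt u)(t)\|_{L^2\cap L^\infty}+W_2\bigl(f(t),\rho(t)\otimes\delta_{v=w(t)}\bigr)\leq Ce^{-\lambda(t-T)},\qquad t\geq T.
\end{equation}
Here $T$ and $C$ depend only on $\lambda$ and on upper bounds for $M$, $R$, $\|u_0\|_{L^1\cap L^2}$ and $\int|v|^4\,df_0$. If $f(T)$ has bounded support in $v$, then \eqref{eq:main1} also holds for $W_\infty$, with $C$ depending on that support.
\end{theorem}

\begin{remark}
By \cite[Theorem 1.1]{R-VNS}, there is a global solution satisfying \eqref{eq:R} if $u_0\in L^1\cap H^1$, $f_0\in L^1\cap L^\infty$, $|v|^2f_0\in L^1_v(L^\infty_x)$, and $\|u_0\|_{H^1}^2+\int|v|^2\,df_0$ is small in terms of the other norms. Theorem \ref{thm:1} thus applies to all these solutions as soon as the fourth moment of $f_0$ is finite. We do not prove \eqref{eq:R} for large data, but Theorem \ref{thm:3} below shows that it is necessary.
\end{remark}

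For smooth solutions one can go past the rate $e^{-t}$ at the level of the macroscopic quantities, and adding phases removes every limitation on the rate.

\begin{theorem}\label{thm:2}
Let $(f,u)$ be as in Theorem \ref{thm:1}, with $u\in L^\infty_{loc}(\R_+;H^s)$ for all $s$. Assume that $f_0$ is smooth, has bounded support in $v$ and satisfies, for some $\beta>3$ and $c>0$,
\begin{equation}\label{eq:f0}
|\d^\gamma_{x,v}f_0(x,v)|\leq C_\gamma\langle x\rangle^{-\beta}\ \hbox{ for all }\gamma,\andf f_0(x,0)\geq c\langle x\rangle^{-\beta}.
\end{equation}
Then, for every $\lambda>0$, there exist $N\in\N$, $T>0$ and a regular solution of (ENS$_N$) on $[T,\infty)$ such that, for $t\geq T$,
\begin{gather}
\|u-\wt u\|_{L^2\cap L^\infty}+\Bigl\|\rho_f-\sum_\alpha\rho^\alpha\Bigr\|_{H^{-1}}+\Bigl\|j_f-\sum_\alpha\rho^\alpha w^\alpha\Bigr\|_{H^{-1}}\leq Ce^{-\lambda t},\label{eq:main2}\\
W_\infty\Bigl(f,\sum_\alpha\rho^\alpha\otimes\delta_{v=w^\alpha}\Bigr)\leq Ce^{-t}.\label{eq:main2b}
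\end{gather}
If $\lambda<2$, then one can take $N=1$.
\end{theorem}

\begin{remark}
Replacing $f$ by a finite sum of Dirac masses with the same first moments is the principle of the quadrature-based moment methods used for sprays, see e.g. \cite{CKM}. Theorem \ref{thm:2} says that, for large time, such closures are accurate to all exponential orders. The lower bound in \eqref{eq:f0} serves only to choose the quadrature smoothly.
\end{remark}

Our last statement shows that the rate cannot be improved, that the particles do need a velocity of their own, and that \eqref{eq:R} cannot be dropped.

\begin{theorem}\label{thm:3}
Let $(f,u)$ be a weak solution with $M>0$, $u_0\in L^1\cap L^2$ and $\int|v|^4\,df_0<\infty$.
\begin{enumerate}
\item Assume \eqref{eq:R} and $\|f(t)\|_{L^\infty}\leq Ce^{3t}$. Then, for any $N$ and any regular solution of (ENS$_N$) with total mass $M$, there is $c>0$ such that, for large $t$,
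$$W_1\Bigl(f,\sum_\alpha\rho^\alpha\otimes\delta_{v=w^\alpha}\Bigr)\geq ce^{-t}.$$
\item Assume \eqref{eq:R} and $\int v\,df_0\neq0$. Then, for any densities $\varrho(t)\geq0$ of mass $M$ and any bounded vector fields $\wt u(t)$,
$$\limsup_{t\to\infty}\,t^{5/2}\Bigl(\|u-\wt u\|_{L^\infty}+W_1(f,\varrho\otimes\delta_{v=\wt u})\Bigr)>0.$$
\item Assume that $\|f(t)\|_{L^\infty}\leq Ce^{3t}$ and that each $f(t)$ has bounded support in $v$. If the conclusion of Theorem \ref{thm:1} holds with $W_\infty$ for some $\lambda>18/19$, then $\rho_f\in L^\infty(\R_+\times\R^3)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The assumptions on $f(t)$ in the third item hold for the usual weak solutions when $f_0$ is bounded with bounded support in $v$, as $u$ then belongs to $L^1_{loc}(\R_+;L^\infty)$, see \cite{DHK,HMM}. In this class, exponential convergence to (ENS) at all rates $\lambda<1$ is thus \emph{equivalent} to the boundedness of the density. The second item rules out every one-velocity model, for instance the inhomogeneous Navier-Stokes system. Whether $\lambda=1$ can be reached for rough data is left open.
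\end{remark}

Let us explain the strategy. In a \emph{given} flow, it is classical that inertial particles are attracted by a slow manifold, see \cite{HS,Jabin}. This produces a solution of (ENS) up to an exponentially small force. The difficulty is to remove that force. If one just solves (ENS) forward in time from the same state, then the error feeds the low frequencies of the fluid, and there is no reason for it to decay exponentially. The initial state of the hydrodynamic solution thus has to be selected by a condition at $t=\infty$. This is the exponential tracking property of the theory of inertial manifolds \cite{FST}, which usually rests on a spectral gap. Here there is none, because the Stokes operator has spectrum $[0,\infty)$, and the coupling with the particles is neither small nor decaying. We rely instead on three facts:
\begin{itemize}
\item in Lagrangian variables for the particles, the leading part of the linearized system is self-adjoint, and its quadratic form has integrable variation in time;
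\item consequently, its adjoint satisfies a Carleman estimate with weight $\exp\int_0^t\ell$, where $\ell(t)$ decreases to $\lambda$ just fast enough to absorb that variation;
\item the boundary term of this estimate has the good sign on the particle velocities when $\lambda<1$, so that one may prescribe them, and keep the corrected solution monokinetic.
\end{itemize}
The computation behind the second point is in the spirit of Agmon and Nirenberg \cite{AN}, and deducing solvability from it by duality is H\"ormander's method \cite{Hor}. The time derivative of our quadratic form is the one that appears in the higher order energy estimates of \cite{R-VNS,R-ENS}.
\medbreak
In Section \ref{s:apriori} we show that weak solutions with bounded density eventually have a Lipschitz norm that is integrable in time. Section \ref{s:correct}, the core of the paper, turns approximate solutions into exact ones. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{s:proofs}, and Theorem \ref{thm:3} in Section \ref{s:optimal}.
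\medbreak
\noindent{\bf Notation.} We write $A\lesssim B$ for $A\leq CB$, and $\cP$ is the Leray projector. For noninteger $s$, $C^s$ is the H\"older space. We often use that, for $1<q<\infty$ and $q\leq\bar q\leq\infty$,
\begin{equation}\label{eq:heat}
\|\nabla^je^{s\Delta}\cP\phi\|_{L^{\bar q}}\lesssim s^{-\frac j2-\frac32(\frac1q-\frac1{\bar q})}\|\phi\|_{L^q},
\end{equation}
as well as the H\"older version of this inequality. For $s\leq1$, one may put $\|\phi\|_{W^{-1,q}}$ on the right at the price of a factor $s^{-1/2}$.

\section{A priori estimates for large time}\label{s:apriori}

In the first three steps, $(f,u)$ satisfies the assumptions of Theorem \ref{thm:1}, and all constants depend only on the quantities listed there.

\subsubsection*{Step 1: Lagrangian description}
By the superposition principle \cite[Theorem 8.2.1]{AGS}, which applies because $\int(|v|^2+|u|^2)\,df$ is bounded, there are a measure space $(\Omega,\mu)$ of mass $M$ and curves $X(\cdot,\omega)$ such that
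$$X''+X'=u(t,X)\andf f(t)\ \hbox{ is the image of $\mu$ under }\ (X(t),X'(t)).$$
For $Z:\Omega\to\R^3$ and a function $G$ on $\Omega$, we denote by $Z_\#G$ the image of the measure $G\mu$ under $Z$. Thus $\rho_f=X_\#1$ and $F=-X_\#X''$. If $Z_\#1\leq R$ and $Y_\#1\leq R$, then for $1<q<\infty$,
\begin{gather}
\|\phi(Z)\|_{L^q_\mu}\leq R^{\frac1q}\|\phi\|_{L^q},\qquad\|Z_\#G\|_{L^q}\leq R^{1-\frac1q}\|G\|_{L^q_\mu},\label{eq:push1}\\
\|Y_\#G-Z_\#G\|_{W^{-1,q}}\leq C_qR^{1-\frac1q}\bigl\||Y-Z|\,G\bigr\|_{L^q_\mu}.\label{eq:push2}
\end{gather}
The first inequality is obvious and the second one is its dual. To get \eqref{eq:push2}, test against $\phi\in W^{1,q'}$ and use the inequality
$$|\phi(y)-\phi(z)|\lesssim|y-z|\bigl(|\nabla\phi|^*(y)+|\nabla\phi|^*(z)\bigr),$$
where $^*$ denotes the maximal function (see \cite{Haj}, and \cite{HMMM} for its use in the context of (VNS)).

\subsubsection*{Step 2: Decay of the energy}
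We claim that
\begin{equation}\label{eq:decay}
E(t)+\int_t^\infty D\,d\tau\lesssim(1+t)^{-3/2}.
\end{equation}
Estimates of this type are proved in \cite{DHK,R-VNS}. We give a short proof that suits our setting, based on Schonbek's Fourier splitting \cite{Sch}. The total momentum $U:=u+\cP j_f$ satisfies
$$U_t-\Delta U=-\Delta\cP j_f-\cP\div\Bigl(u\otimes u+\int v\otimes v\,f\,dv\Bigr).$$
As $\|j_f\|_{L^1}^2\leq2ME(0)$, Duhamel's formula gives $|\wh u(t,\xi)|\lesssim1+|\xi|\int_0^tE$. Furthermore,
$$\int|v|^2\,df\leq2D+2\|\rho_f\|_{L^{3/2}}\|u\|_{L^6}^2\lesssim D.$$
Hence there is $c\in(0,1)$ such that, for all $r\in(0,1]$,
$$cr^2E\leq D+Cr^5\Bigl(1+r\int_0^tE\Bigr)^2.$$
Take $r^2=t_*/(t_*+t)$ with $t_*=2/c$. By \eqref{eq:energy}, in the sense of distributions,
$$\frac d{dt}\bigl((t_*+t)^2E\bigr)\lesssim(t_*+t)^{-1/2}\Bigl(1+(t_*+t)^{-1/2}\int_0^tE\Bigr)^2.$$
Inserting $E\leq E(0)$ on the right gives $E\lesssim(1+t)^{-1/2}$. Inserting this new bound gives $E\lesssim(1+t)^{-3/2}$, and \eqref{eq:decay} follows from \eqref{eq:energy}.

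\subsubsection*{Step 3: The Lipschitz bound}
Let $\cA$ be the class of nonnegative functions $\phi$ such that
$$\phi(t)\lesssim t^{-3/4}\andf\int_t^\infty\phi\,d\tau\lesssim t^{-1/4}\quad\hbox{for large }t.$$
It is stable under sums, products, and convolution with integrable functions supported in $[0,1]$. We claim that
\begin{equation}\label{eq:A}
\|u\|_{C^{9/8}}+\|\nabla u\|_{L^2}+\|X'\|_{L^4_\mu}\in\cA.
\end{equation}
By \eqref{eq:decay} and the Cauchy-Schwarz inequality on dyadic intervals, $\int_t^\infty\sqrt D\lesssim(1+t)^{-1/4}$. Therefore $d(t):=(\int_{t-2}^tD)^{1/2}$ and $\int_0^te^{s-t}\sqrt{D}\,ds$ are in $\cA$. Since $\mu$ is finite, we have $\|u(X)\|_{L^4_\mu}\lesssim\|u\|_{L^6}\lesssim\|\nabla u\|_{L^2}$. The equation of $X$ then shows that $\|X'\|_{L^4_\mu}\in\cA$.

Next, subtract from \eqref{eq:energy} the energy identity for the curves $X$. It follows that $u$ is a Leray solution of the Navier-Stokes equations with force $F$, which satisfies the energy inequality from almost every time. Note that $\|F\|_{L^2}^2\leq RD$. For large $t$, pick such a time $s\in(t-2,t-1)$ with $\|\nabla u(s)\|_{L^2}\leq2d(t)$. As $d(t)$ is small, the classical estimate
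$$\frac d{dt}\|\nabla u\|_{L^2}^2\lesssim\|\nabla u\|_{L^2}^6+\|F\|_{L^2}^2$$
provides a strong solution on $[s,t]$ starting from $u(s)$. It coincides with $u$ by Serrin's weak-strong uniqueness theorem, see \cite[Chap. V]{Sohr}. Hence $u$ is continuous in $H^1$ for large times, and $\|\nabla u(t)\|_{L^2}\lesssim d(t)$. By \eqref{eq:push1}, we also get $\|F\|_{L^4}\in\cA$.

Finally, we use Duhamel's formula on $[t-1,t]$ and \eqref{eq:heat} four times. We find successively that the following implications hold between memberships of $\cA$:
$$\begin{gathered}
\|u\otimes u\|_{L^3}\Rightarrow\|u\|_{L^{12}},\qquad\|u\otimes u\|_{L^6}\Rightarrow\|u\|_{L^\infty},\\
\|u\cdot\nabla u\|_{L^2}\Rightarrow\|\nabla u\|_{L^4},\qquad\|u\cdot\nabla u\|_{L^4}\Rightarrow\|u\|_{C^{9/8}}.
\end{gathered}$$
The singularities of the kernels are $s^{-7/8}$, $s^{-3/4}$, $s^{-7/8}$ and $s^{-15/16}$, respectively. Each time, the contributions of $e^\Delta u(t-1)$ and of $F$ are controlled through $\|\nabla u\|_{L^2}$ and $\|F\|_{L^4}$. This proves \eqref{eq:A}.

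\subsubsection*{Step 4: Monokinetic flows}
The first part of the next lemma is a form of the change of variables used in \cite{HMM}. The second part says that a bound on the density passes to any monokinetic cloud that is asymptotic to the given one.

\begin{lemma}\label{l:flow}
Let $\wt u$ be bounded and continuous on $\R_+\times\R^3$, with $\int_0^\infty\|\nabla\wt u\|_{L^\infty}\,dt\leq1/4$, and let $v\in\R^3$. Let $\Psi_t(y)$ solve $\Psi''+\Psi'=\wt u(t,\Psi)$ with $\Psi_0=y$ and $\Psi'_0=v$. Then $\Lip(\Psi_t-\id)\leq1/3$, and $w(t):=\Psi'_t\circ\Psi_t^{-1}$ satisfies
$$w_t+w\cdot\nabla w=\wt u-w\andf\|w(t)\|_{W^{1,\infty}}\lesssim e^{-t}|v|+\int_0^te^{s-t}\|\wt u\|_{W^{1,\infty}}\,ds.$$
Moreover, let $Y(t,\omega)=\Psi_t(Y(0,\omega))$. Assume that $Y(t)-Z(t)\to0$ $\mu$-a.e. as $t\to\infty$, and that $Z(t)_\#1\leq R$ for all $t$. Then $Y(t)_\#1\leq8R$ for all $t$.
\end{lemma}
\begin{proof}
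We have
$$\Psi_t(y)=y+(1-e^{-t})v+\int_0^t(1-e^{s-t})\,\wt u(s,\Psi_s(y))\,ds.$$
Gronwall's lemma gives $\Lip(\Psi_t-\id)\leq e^{1/4}-1<1/3$, and the properties of $w$ follow by differentiating in time. The map $\Theta_s:=\Psi_t\circ\Psi_s^{-1}$ and its inverse are $2$-Lipschitz. Hence $(\Theta_s(Z(s)))_\#1\leq8R$, and $|\Theta_s(Z(s))-Y(t)|\leq2|Z(s)-Y(s)|$. It remains to let $s\to\infty$.
\end{proof}

\section{From approximate to exact solutions}\label{s:correct}

We fix $M,R\geq1$, exponents $0<\lambda<\lambda_*$ and $p\in[4,\infty)$, and we set $\kappa:=\lambda(1-3/p)$. In this section, the constants depend only on these parameters.

We are given a measure space $(\Omega,\mu)$ of mass at most $M$, curves $Z(\cdot,\omega)$, and a divergence-free field $u\in\cC(\R_+;H^1)$ such that
\begin{equation}\label{eq:approx}
Z''+Z'=u(t,Z)\andf u_t-\Delta u+\cP\div(u\otimes u)=\cP(g-Z_\#Z'').
\end{equation}
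We assume that for some function $a$ and some $\eps>0$, and for all $t\geq0$ and $q\in[2,p]$,
\begin{gather}
\|u(t)\|_{L^2}\leq1,\qquad\|u(t)\|_{W^{1,\infty}}+\|Z'(t)\|_{L^\infty_\mu}\leq a(t),\qquad\|a\|_{L^1\cap L^\infty}\leq\eps,\label{eq:H1}\\
\|g(t)\|_{L^q}+e^{\lambda_*t}\|g(t)\|_{W^{-1,q}}\leq\eps.\label{eq:H2}
\end{gather}
We consider two situations.
\begin{itemize}
\item[(I)] $\lambda_*<1$, $Z'(0)=0$ and $Z(t)_\#1\leq R$ for all $t$. We then set $N=1$.
\item[(II)] $\kappa>1$, $\Omega=\R^3\times\{1,\dots,N\}$, and $\mu$ has density $\mu^\alpha(y)$ on the $\alpha$-th copy of $\R^3$, with $\sum_\alpha\|\mu^\alpha\|_{L^\infty}\leq R$. Furthermore, on each copy,
$$\Lip_y(Z(t)-\id)\leq1/4\andf\Lip_yZ'(t)+\|\nabla^2u(t)\|_{L^\infty}\leq a(t).$$
\end{itemize}
In both cases, $Z(t)_\#1\leq8R$.

\begin{proposition}\label{p:correct}
If $\eps$ is small enough, then there are a regular solution of (ENS$_N$) on $\R_+$ and curves $Y(\cdot,\omega)$ such that $\sum_\alpha\rho^\alpha\otimes\delta_{v=w^\alpha}$ is the image of $\mu$ under $(Y,Y')$, $Y_\#1\leq8R$, and
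$$\|(\wt u-u)(t)\|_{L^2\cap L^\infty}+\|(Y-Z,Y'-Z')(t)\|_{L^\infty_\mu}\leq C\eps e^{-\lambda t}.$$
\end{proposition}

The rest of the section is devoted to the proof.

\subsubsection*{Step 1: The weight}
Set $\lambda_1:=(\lambda+\lambda_*)/2$ and $\sigma:=\min(1,\kappa,\lambda_1-\lambda)$, then
$$b(t):=2(\lambda_1+1)\sqrt{8R}\,a(t)+\frac{\sigma^2}2e^{-\sigma t},\quad\ell(t):=\lambda+\int_t^\infty b\,ds,\quad m(t):=\exp\int_0^t\ell\,ds.$$
For small $\eps$ we have $b\leq1$ and $\lambda\leq\ell\leq\lambda_1$. Moreover,
\begin{equation}\label{eq:b}
\|b^{-\frac12}a\|_{L^2}\lesssim\sqrt\eps\andf\|b^{-\frac12}e^{-\kappa t}\|_{L^2}+\|b^{-\frac12}me^{-\lambda_*t}\|_{L^2}\lesssim1.
\end{equation}
For a Banach space $B$, we write $\|\phi\|_{m,B}:=\sup_{t\geq0}m(t)\|\phi(t)\|_B$. We define
$$\cJ\phi(t):=\begin{cases}\ \ \int_0^te^{s-t}\phi(s)\,ds&\hbox{in case (I)},\\[1ex]-\int_t^\infty e^{s-t}\phi(s)\,ds&\hbox{in case (II)},\end{cases}\qquad\cT\phi(t):=-\int_t^\infty\cJ\phi\,ds.$$
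Thus $\theta=\cT\phi$ solves $\theta''+\theta'=\phi$, with $\theta'=\cJ\phi$. In case (I), $\theta'(0)=0$. As $[\lambda,\lambda_1]$ lies in $(0,1)$ in case (I) and in $(1,\infty)$ in case (II), the operators $\cJ$ and $\cT$ are bounded for the norms $\|\cdot\|_{m,B}$. The same is true with the weights $e^{\kappa t}$ and $e^{\lambda_*t}$ in place of $m$.

\subsubsection*{Step 2: A Carleman estimate}
Let $H:=L^2_{\div}\times L^2_\mu$ and $V:=H^1_{\div}\times L^2_\mu$, where the index $\div$ stands for divergence-free fields. In this step, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $H$. For $\phi=(\phi_1,\phi_2)\in H^2_{\div}\times L^2_\mu$, set
$$A(t)\phi:=\Bigl(-\Delta\phi_1+\cP Z_\#\bigl(\phi_1(Z)-\phi_2\bigr),\ \phi_2-\phi_1(Z)\Bigr)\with Z=Z(t).$$
This operator is symmetric, with quadratic form
$$Q_t(\phi):=\|\nabla\phi_1\|_{L^2}^2+\|\phi_1(Z)-\phi_2\|_{L^2_\mu}^2.$$
For fixed $\phi$, the map $t\mapsto\phi_1(Z(t))$ is Lipschitz with values in $L^2_\mu$, by \eqref{eq:push1} and a density argument. The time derivative of the form is
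$$\dot Q_t(\phi)=2\int\bigl(\phi_1(Z)-\phi_2\bigr)\cdot\bigl(Z'\cdot\nabla\phi_1(Z)\bigr)\,d\mu,$$
whence
\begin{equation}\label{eq:Qdot}
|\dot Q_t(\phi)|\leq\sqrt{8R}\,a(t)\,Q_t(\phi).
\end{equation}
Let $n^2:=\lambda_1+8R/|1-\lambda_1|$. Let $\cD$ be the space of those $\phi\in\cC^1_c([0,\infty);H^2_{\div}\times L^2_\mu)$ such that $\wh\phi_1(0,\xi)=0$ for $|\xi|\leq n$ and, in case (II) only, $\phi_2(0)=0$. Setting $B:=A-\ell$, we claim that
\begin{equation}\label{eq:carleman}
\int_0^\infty b\,\|\phi\|_V^2\,dt\lesssim\int_0^\infty\|-\phi'+B\phi\|^2\,dt\quad\hbox{for all }\phi\in\cD.
\end{equation}
Indeed, since $\ell'=-b$, we have
$$\frac d{dt}\langle B\phi,\phi\rangle=2\langle B\phi,\phi'\rangle+\dot Q_t(\phi)+b\|\phi\|^2.$$
Expanding the square thus gives
\begin{equation}\label{eq:square}
\int_0^\infty\!\|-\phi'+B\phi\|^2dt=\langle B\phi,\phi\rangle|_{t=0}+\int_0^\infty\!\Bigl(\|\phi'\|^2+\|B\phi\|^2+b\|\phi\|^2+\dot Q_t(\phi)\Bigr)dt.
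\end{equation}
The boundary term is nonnegative. In case (II), it is at least $(n^2-\lambda_1)\|\phi_1(0)\|_{L^2}^2$. In case (I), we use that
$$|x-y|^2-\lambda_1|y|^2\geq-\frac{\lambda_1}{1-\lambda_1}|x|^2\quad\hbox{for all }x,y\in\R^3.$$
Together with \eqref{eq:push1}, this yields
$$\langle B\phi,\phi\rangle|_{t=0}\geq\Bigl(n^2-\lambda_1-\frac{8R\lambda_1}{1-\lambda_1}\Bigr)\|\phi_1(0)\|_{L^2}^2\geq0.$$
Next, we observe that
\begin{equation}\label{eq:QB}
Q_t(\phi)=\langle B\phi,\phi\rangle+\ell\|\phi\|^2\leq\|B\phi\|^2+(\lambda_1+1)\|\phi\|^2.
\end{equation}
By \eqref{eq:Qdot} and the definition of $b$, it follows that $|\dot Q_t(\phi)|\leq\frac12\|B\phi\|^2+\frac12b\|\phi\|^2$. So \eqref{eq:square} is at least $\frac12\int(\|B\phi\|^2+b\|\phi\|^2)\,dt$. Using \eqref{eq:QB} again and $b\leq1$, we obtain \eqref{eq:carleman}.

\subsubsection*{Step 3: Solving the linear system}
Let $r=(r_1,r_2)$ be such that
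$$\cN_0:=\|mb^{-\frac12}r\|_{L^2(\R_+;H^{-1}\times L^2_\mu)}<\infty.$$
By \eqref{eq:carleman}, the linear form $-\phi'+B\phi\mapsto\int_0^\infty m\langle r,\phi\rangle\,dt$ is well defined on the subspace $(-\d_t+B)\cD$ of $L^2(\R_+;H)$, and has norm at most $C\cN_0$. By the Riesz theorem, there is a unique $z$ in the closure of this subspace such that
\begin{equation}\label{eq:riesz}
\int_0^\infty\langle z,-\phi'+B\phi\rangle\,dt=\int_0^\infty m\langle r,\phi\rangle\,dt\quad\hbox{for all }\phi\in\cD.
\end{equation}
The map $r\mapsto z$ is linear, and $\|z\|_{L^2(\R_+;H)}\lesssim\cN_0$. Set $(k,\eta):=z/m$. Taking test functions that vanish near $t=0$, we find that
\begin{equation}\label{eq:linear}
\left\{\begin{aligned}
&k_t-\Delta k=\cP G\with G:=r_1+Z_\#\bigl(\eta-k(Z)\bigr),\\
&\eta'+\eta=k(Z)+r_2.
\end{aligned}\right.
\end{equation}
In particular, $z$ is bounded by $C\cN_0$ in $H^1(0,1;H^{-2}\times L^2_\mu)$. Integrating by parts in \eqref{eq:riesz} then shows that $\langle z(0),\phi(0)\rangle=0$ for all $\phi\in\cD$. Hence $\wh k(0,\cdot)$ is supported in $\{|\xi|\leq n\}$, so that
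\begin{equation}\label{eq:k0}
\|k(0)\|_{H^3}\lesssim\cN_0.
\end{equation}
In case (I), we also get $\eta(0)=0$. In case (II), $m\eta\in L^2(\R_+;L^2_\mu)$ and $m\geq e^{\lambda t}$ with $\lambda>1$. In both cases, therefore,
\begin{equation}\label{eq:eta}
\eta=\cJ\bigl(k(Z)+r_2\bigr).
\end{equation}

\subsubsection*{Step 4: Pointwise estimates for the linear system}
Set
$$\cN:=\cN_0+\max_{q\in\{2,4,p\}}\bigl(\|r_1\|_{m,W^{-1,q}}+\|r_2\|_{m,L^q_\mu}\bigr)\andf\cN_1:=\cN+\|r_1\|_{L^\infty(\R_+;L^p)}.$$
We claim that
\begin{equation}\label{eq:k}
\|k\|_{m,L^2\cap L^\infty}+\|k_t\|_{L^\infty(\R_+;H^{-2})}\lesssim\cN\andf\|\nabla k(t)\|_{L^\infty}\lesssim\cN^{1-\frac3p}\cN_1^{\frac3p}e^{-\kappa t}.
\end{equation}
First, $(\d_t-\Delta+1)(mk)=m\cP G+(1+\ell)mk$ is bounded by $C\cN_0$ in $L^2(\R_+;H^{-1})$. The energy estimate and \eqref{eq:k0} give $k\in\cC(\R_+;L^2)$ and $\|k\|_{m,L^2}\lesssim\cN_0$. Next, by \eqref{eq:eta} and \eqref{eq:push1},
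\begin{equation}\label{eq:G}
\|\eta\|_{m,L^q_\mu}+\|G\|_{m,W^{-1,q}}\lesssim\cN+\|k\|_{m,L^q},\qquad q\in\{2,4,p\}.
\end{equation}
With $q=2$, this gives the bound on $k_t$. For $t_0:=\max(t-1,0)$, we now write
$$k(t)=e^{(t-t_0)\Delta}k(t_0)+\int_0^{t-t_0}e^{s\Delta}\cP G(t-s)\,ds.$$
The first term is bounded by $C\cN/m(t)$ in $H^3$. For $s\leq1$, the operator $e^{s\Delta}\cP$ maps $H^{-1}$ to $L^4$, and $W^{-1,4}$ to $L^\infty$, with norms $O(s^{-7/8})$. So \eqref{eq:G} with $q=2$ gives $\|k\|_{m,L^4}\lesssim\cN$, and then \eqref{eq:G} with $q=4$ gives $\|k\|_{m,L^\infty}\lesssim\cN$. Taking $q=p$, we deduce that
$$\|G(t)\|_{W^{-1,p}}\lesssim\cN e^{-\lambda t}\andf\|G(t)\|_{L^p}\lesssim\cN_1.$$
Therefore, by \eqref{eq:heat},
$$\|\nabla k(t)\|_{L^\infty}\lesssim\cN e^{-\lambda t}+\int_0^\infty s^{-\frac3{2p}}\min\Bigl(\frac{\cN e^{-\lambda t}}s,\frac{\cN_1}{\sqrt s}\Bigr)ds\lesssim\bigl(\cN e^{-\lambda t}\bigr)^{1-\frac3p}\cN_1^{\frac3p}.$$

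\subsubsection*{Step 5: The trajectories in a perturbed flow}
Let $\delta\geq\eps$ be small. We denote by $\cK$ the set of continuous divergence-free fields $h$ on $\R_+\times\R^3$ such that
$$\|h\|_{m,L^2\cap L^\infty}\leq\delta,\qquad\|\nabla h(t)\|_{L^\infty}\leq\delta e^{-\kappa t},\qquad\|h(t)-h(s)\|_{H^{-2}}\leq|t-s|.$$
Mollifying in $x$ shows that $\cK$ is equicontinuous. It is thus a compact convex set for the topology of locally uniform convergence.

Let $h\in\cK$ and $\wt u:=u+h$. As $\|\nabla\wt u\|_{L^\infty}\leq2\delta$, for each $\omega$ the equation
\begin{equation}\label{eq:theta}
\theta=\cT\bigl(\wt u(t,Z+\theta)-u(t,Z)\bigr)
\end{equation}
is solved by contraction, with weight $m$ or $e^{\kappa t}$. We get
\begin{equation}\label{eq:thetabound}
\|(\theta,\theta',\theta'')\|_{m,L^\infty_\mu}\lesssim\delta.
\end{equation}
The curves $Y:=Z+\theta$ satisfy $Y''+Y'=\wt u(t,Y)$. With $\wt a(t):=a(t)+\delta e^{-\kappa t}$, we have
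\begin{equation}\label{eq:wta}
\|\wt u\|_{W^{1,\infty}}+\|(Y',Y'')\|_{L^\infty_\mu}\lesssim\wt a.
\end{equation}
We claim that $Y_\#1\leq8R$, and that the image of $\mu$ under $(Y,Y')$ has the form $\sum_\alpha\rho^\alpha\otimes\delta_{v=w^\alpha}$, where $(\rho^\alpha,w^\alpha)$ solves the first line of (ENS$_N$) and $w^\alpha\in(L^1\cap L^\infty)(\R_+;W^{1,\infty})$.

In case (I) we have $Y'(0)=0$, and the claim follows from Lemma \ref{l:flow} with $v=0$. In case (II), we write the argument of $\cT$ in \eqref{eq:theta} as
$$\int_0^1\theta\cdot\nabla u(t,Z+s\theta)\,ds+h(t,Z+\theta).$$
As long as $\Lip_y\theta\leq1$, its Lipschitz constant in $y$ is at most
$$C\eps\bigl(\Lip_y\theta+\|\theta\|_{L^\infty}\bigr)+C\delta e^{-\kappa t}.$$
Since $\cT$ and $\cJ$ are bounded with weight $e^{\kappa t}$, the Picard iterates, and hence their limit, satisfy $\Lip_y(\theta,\theta')(t)\lesssim\delta e^{-\kappa t}$. So, on the $\alpha$-th copy of $\R^3$, the map $Y^\alpha(t)$ satisfies $\Lip(Y^\alpha(t)-\id)\leq1/2$. We take $w^\alpha:=(Y^\alpha)'\circ(Y^\alpha)^{-1}$, and we let $\rho^\alpha$ be the image of $\mu^\alpha\,dy$ under $Y^\alpha$. The claim follows.

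\subsubsection*{Step 6: The fixed point}
For $h\in\cK$, we set
$$\begin{aligned}
r_2&:=\wt u(Y)-\wt u(Z),\\
r_1&:=-g-\div(u\otimes h+h\otimes\wt u)-\bigl(Y_\#Y''-Z_\#Y''\bigr)-Z_\#r_2,
\end{aligned}$$
and we let $(k,\eta)$ be the solution built in Step 3. By \eqref{eq:push1}, \eqref{eq:push2}, \eqref{eq:H2}, \eqref{eq:thetabound} and \eqref{eq:wta}, we have for $q\in\{2,4,p\}$,
$$m\bigl(\|r_1\|_{W^{-1,q}}+\|r_2\|_{L^q_\mu}\bigr)\lesssim\eps me^{-\lambda_*t}+\delta\,\wt a.$$
Because of \eqref{eq:b}, this implies that
$$\cN\lesssim\eps+(\sqrt\eps+\delta)\delta.$$
In $L^p$, we estimate the terms of $r_1$ separately, and we write the convection term as $u\cdot\nabla h+h\cdot\nabla\wt u$. This gives $\cN_1\lesssim\delta$.

Now take $\delta=L\eps$. Then $\cN/\delta\lesssim L^{-1}+\sqrt\eps+L\eps$, which can be made as small as we wish by choosing first $L$ large, then $\eps$ small. Hence \eqref{eq:k} ensures that $h\mapsto k$ maps $\cK$ to itself.

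This map is continuous. Indeed, let $h_j\to h$ in $\cK$. For each $\omega$, we have
$$\sup_{t\geq0}e^{\kappa t}|(h_j-h)(t,Y)|\to0,$$
because $\kappa<\lambda$. By \eqref{eq:theta}, $(Y_j,Y_j',Y_j'')\to(Y,Y',Y'')$ pointwise. By dominated convergence, the corresponding source terms converge in the sense of distributions. As they are bounded for the Hilbert norm $\cN_0$, they converge weakly for that norm. The map of Step 3 being linear and bounded, $k_j\rightharpoonup k$ in $L^2(\R_+\times\R^3)$. By compactness, $k_j\to k$ in $\cK$.

The Schauder-Tychonoff theorem now provides $h\in\cK$ such that $k=h$. Since $\wt u(Y)-u(Z)=h(Z)+r_2$, Relations \eqref{eq:eta} and \eqref{eq:theta} give
$$\eta=\theta'\andf\eta-h(Z)=r_2-\theta''.$$
Inserting this in \eqref{eq:linear}, we obtain
$$h_t-\Delta h=\cP\bigl(-g-\div(\wt u\otimes\wt u-u\otimes u)-Y_\#Y''+Z_\#Z''\bigr).$$
Adding \eqref{eq:approx}, we conclude that
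$$\wt u_t-\Delta\wt u+\cP\div(\wt u\otimes\wt u)=-\cP Y_\#Y''=\cP\sum_\alpha\rho^\alpha(w^\alpha-\wt u).$$
So we have a solution of (ENS$_N$). Finally, $\wt u(0)\in H^1$ by \eqref{eq:k0}, and $\wt u\cdot\nabla\wt u$ and $Y_\#Y''$ belong to $(L^1\cap L^2)(\R_+;L^2)$. Hence $\wt u\in\cC_b(\R_+;H^1)$ and $\nabla\wt u\in L^2(\R_+;H^1)$, and the solution is regular. The announced estimate follows from \eqref{eq:thetabound} and the definition of $\cK$.\qed

\section{The proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{s:proofs}

In view of Proposition \ref{p:correct}, we only have to construct approximate solutions.

\subsection{The case of weak solutions}
Fix $\lambda_*\in(\lambda,1)$ and $p=4$. We take $T$ large and translate time so that $T$ becomes $0$. By \eqref{eq:decay} and \eqref{eq:A}, we then have $\|u(t)\|_{L^2}\leq1$ and
$$\|u\|_{(L^1\cap L^\infty)(\R_+;W^{1,\infty})}+\sup_{t\geq0}\|X'(t)\|_{L^4_\mu}\leq\eps_1\with\eps_1\lesssim T^{-1/4}.$$
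Let $\cT$ be the operator of case (I). For each $\omega$, we solve
$$\vartheta=e^{-t}X'(0)+\cT\bigl(u(t,X+\vartheta)-u(t,X)\bigr)$$
by contraction with weight $e^{\lambda_*t}$. The solution satisfies
\begin{equation}\label{eq:vartheta}
|\vartheta|+|\vartheta'|+|\vartheta''|\lesssim e^{-\lambda_*t}|X'(0)|.
\end{equation}
The curves $Z:=X+\vartheta$ solve $Z''+Z'=u(t,Z)$ with $Z'(0)=0$. Hence
$$|Z'(t)|\leq\int_0^te^{s-t}\|u\|_{L^\infty}\,ds,$$
and \eqref{eq:H1} holds with $\eps=C\eps_1$. Lemma \ref{l:flow} ensures that $Z_\#1\leq8R$. Furthermore, \eqref{eq:approx} holds with
$$g:=Z_\#Z''-X_\#X''=\bigl(Z_\#Z''-X_\#Z''\bigr)+X_\#\vartheta''.$$
By \eqref{eq:push1}, \eqref{eq:push2} and \eqref{eq:vartheta}, we have for $2\leq q\leq4$,
$$\|g(t)\|_{L^q}\lesssim\eps_1\andf\|g(t)\|_{W^{-1,q}}\lesssim\eps_1e^{-\lambda_*t}.$$
For large $T$, we may thus apply case (I) of Proposition \ref{p:correct}, with $8R$ in place of $R$. It gives a regular solution of (ENS), the estimate of $u-\wt u$, and
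$$|X-Y|+|X'-Y'|\lesssim\bigl(\eps_1+|X'(0)|\bigr)e^{-\lambda t}\quad\mu\hbox{-a.e.}$$
This bounds both $W_2$ and $W_\infty$ as claimed.\qed

\subsection{The case of smooth solutions}
One may assume that $\lambda>1$. Fix $T_0$ such that $\int_{T_0}^\infty\|\nabla u\|_{L^\infty}\,dt\leq1/4$. As $u$ is smooth, $f$ is given by the method of characteristics. In particular, $f(T_0)$ has bounded support in $v$ and satisfies the upper bounds in \eqref{eq:f0}.

\subsubsection*{Step 1: Higher order estimates}
We claim that
\begin{equation}\label{eq:high}
\|u\|_{C^s}\in(L^1\cap L^\infty)(T_0,\infty)\quad\hbox{for all noninteger }s>1.
\end{equation}
Following \cite{BEHK,Lem2}, we decompose $f$ into a continuum of phases. Let $w^v$ be given by Lemma \ref{l:flow} for the field $u$, with $w^v(T_0)=v$. Let $\rho^v$ be the density transported by $w^v$, with $\rho^v(T_0)=f(T_0,\cdot,v)$. Then
\begin{equation}\label{eq:phases}
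f=\int\rho^v\otimes\delta_{w^v}\,dv\andf F=\int\rho^v(w^v-u)\,dv,
\end{equation}
where $v$ ranges over a bounded set.

Suppose that \eqref{eq:high} holds for some $s>1$. Since $\nabla w^v\in L^1(T_0,\infty;L^\infty)$, the H\"older estimates for transport equations \cite[Theorem 3.14]{BCD} give
$$\|w^v(t)\|_{C^s}\lesssim e^{T_0-t}+\int_{T_0}^te^{\tau-t}\|u\|_{C^s}\,d\tau,\quad\hbox{and then}\quad\|\rho^v(t)\|_{C^{s-1}\cap L^1}\lesssim1.$$
Hence $F$ and $u\cdot\nabla u$ belong to $(L^1\cap L^\infty)(T_0,\infty;C^{s-1}\cap L^2)$. As $\cP$ is bounded on $C^{s-1}\cap L^2$, Duhamel's formula on $[t-1,t]$ yields \eqref{eq:high} for $s+1/2$. Starting from $s=9/8$, which is given by \eqref{eq:A}, we obtain the claim. Note that $w:=w^0$ also satisfies \eqref{eq:high}.

\subsubsection*{Step 2: The limit of the rescaled distribution}
In the variables $x$ and $c:=e^t(v-w(t,x))$, the characteristics obey
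\begin{equation}\label{eq:xc}
x'=w(t,x)+e^{-t}c,\qquad c'=-c\cdot\nabla w(t,x).
\end{equation}
This field is divergence-free, and $|c|$ varies by at most a constant factor along its trajectories. On each set $\R^3\times\{|c|\leq r\}$, the uniform norms of the field and of all its derivatives are integrable in time. Hence the flow extends to $t=\infty$. Let $\Phi_t(y,z)$ be the state at time $t$ of the trajectory that tends to $(y,z)$. On the above sets, $\Phi_t^{\pm1}-\id$ and all its derivatives are bounded for $t\geq T_0$, and tend uniformly to $0$ as $t\to\infty$.

The function
$$\ff(t,x,c):=e^{-3t}f\bigl(t,x,w(t,x)+e^{-t}c\bigr)$$
is constant along \eqref{eq:xc}. So $\ff_\infty:=\ff(t)\circ\Phi_t$ does not depend on $t$. It is supported in some set $\{|z|\leq r\}$, and all its derivatives are $O(\langle y\rangle^{-\beta})$.

Consider the limit position $y(x_0)$ of the particle that starts from $(x_0,0)$ at time $0$. It is continuous in $x_0$, and $|y(x_0)-x_0|\leq\int_0^\infty\|u\|_{L^\infty}\,dt$. By Brouwer's theorem, $x_0\mapsto y(x_0)$ is onto. Along the corresponding trajectory, $\ff$ equals $f_0(x_0,0)$. Hence, by \eqref{eq:f0}, $\sup_z\ff_\infty(y,z)\gtrsim\langle y\rangle^{-\beta}$ for all $y$.

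To summarize, $\Gamma(y,z):=\langle y\rangle^\beta\ff_\infty(y,z)$ is bounded together with all its derivatives, and there is $c_0>0$ such that each $\Gamma(y,\cdot)$ is larger than $c_0$ on some ball of radius $c_0$.

\subsubsection*{Step 3: A quadrature formula}
Set $K=1$ if $\lambda<2$. Otherwise, take any integer $K\geq\lambda$. We construct nodes $z^\alpha(y)$ and weights $\mu^\alpha(y)\geq0$ such that
\begin{equation}\label{eq:quad}
\sum_{\alpha=1}^N\mu^\alpha(y)\,\pi(z^\alpha(y))=\int\ff_\infty(y,z)\,\pi(z)\,dz\quad\hbox{for all polynomials $\pi$ of degree}\leq K,
\end{equation}
and such that $z^\alpha$ and $\langle y\rangle^\beta\mu^\alpha$ are bounded together with all their derivatives.

If $K=1$, take $N=1$, and let $\mu^1(y)$ and $z^1(y)$ be the mass and the barycenter of $\ff_\infty(y,\cdot)$. The bounds hold because $\int\Gamma\,dz$ is bounded from below.

In general, let $(\pi_i)$ be a basis of the polynomials of degree at most $K$. By Step 2, the matrix $(\int\Gamma\pi_i\pi_j\,dz)$ is positive definite, uniformly in $y$. Take as nodes the points of $\tau\Z^3\cap\{|z|\leq r\}$, with $\tau$ small. The associated Riemann sums approximate the integrals of $\Gamma\pi_i$ and $\Gamma\pi_i\pi_j$ within $O(\tau)$, uniformly in $y$. So there is a unique polynomial $\Pi_y$ of degree at most $K$ such that
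$$\tau^3\sum_\alpha\Gamma(y,z^\alpha)\bigl(1+\Pi_y(z^\alpha)\bigr)\pi_i(z^\alpha)=\int\Gamma(y,z)\,\pi_i(z)\,dz\quad\hbox{for all }i.$$
Its coefficients are $O(\tau)$, and all their derivatives in $y$ are bounded. The weights
$$\mu^\alpha(y):=\tau^3\,\ff_\infty(y,z^\alpha)\bigl(1+\Pi_y(z^\alpha)\bigr)$$
are thus nonnegative, and have the required properties.

\subsubsection*{Step 4: The moments agree to high order}
Let $\Omega$ and $\mu$ be as in case (II), with the above weights, and define
$$(Z^\alpha,c^\alpha)(t,y):=\Phi_t(y,z^\alpha(y)).$$
The curves $Z^\alpha$ solve $Z''+Z'=u(t,Z)$, and $Z'=w(t,Z)+e^{-t}c^\alpha$. For large $t$, each $Z^\alpha(t,\cdot)$ is a diffeomorphism close to the identity. For a multi-index $\gamma\in\N^3$, set
$$\cM_\gamma(t,x):=\int c^\gamma\,\ff(t,x,c)\,dc-Z_\#\bigl((c^\alpha)^\gamma\bigr)(t,x).$$
All the derivatives of $\cM_\gamma$ in $x$ are $O(\langle x\rangle^{-\beta})$, uniformly for large $t$. If $|\gamma|\leq K$, they tend to $0$ pointwise by \eqref{eq:quad}. So each $\cM_\gamma$ is bounded in every $H^s$, and it tends to $0$ in $H^s$ if $|\gamma|\leq K$.

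As $\cM_\gamma$ is a moment of the difference of two measures transported by \eqref{eq:xc}, we have
$$\d_t\cM_\gamma+\div(w\cM_\gamma)+\sum_{i,j}\gamma_i\,\d_jw_i\,\cM_{\gamma-e_i+e_j}=-e^{-t}\sum_j\d_j\cM_{\gamma+e_j}.$$
Denote by $\cM_{(n)}$ the family of the moments of order $n$. All the coefficients on the left are integrable in time, together with their derivatives. The $H^s$ energy estimate, performed backward from $t=\infty$, thus gives for integer $s\geq0$,
$$\|\cM_{(n)}(t)\|_{H^s}\lesssim\int_t^\infty e^{-\tau}\|\cM_{(n+1)}(\tau)\|_{H^{s+1}}\,d\tau,\qquad0\leq n\leq K.$$
By downward induction, $\|\cM_{(n)}(t)\|_{H^s}\lesssim e^{-(K+1-n)t}$ for all $s$. Now
$$\rho_f-Z_\#1=\cM_{(0)}\andf j_f-Z_\#Z'=w\cM_{(0)}+e^{-t}\cM_{(1)}.$$
Moreover, \eqref{eq:approx} holds with $g:=(j_f-Z_\#Z')-(\rho_f-Z_\#1)u$. Hence, for all $s$,
\begin{equation}\label{eq:moments}
\|\rho_f-Z_\#1\|_{H^s}+\|j_f-Z_\#Z'\|_{H^s}+\|g\|_{H^s}\lesssim e^{-(K+1)t}.
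\end{equation}

\subsubsection*{Step 5: Conclusion}
Take $\lambda_*=K+1>\lambda$, and $p\geq4$ such that $\lambda(1-3/p)>1$. By the previous steps, after a translation by a large time $T$, all the assumptions of case (II) hold with $\eps$ as small as needed. Proposition \ref{p:correct} provides a regular solution of (ENS$_N$). Estimate \eqref{eq:main2} follows from that proposition, \eqref{eq:moments}, \eqref{eq:push1} and \eqref{eq:push2}.

To prove \eqref{eq:main2b}, observe that $\ff_\infty$ and $\mu$ have the same marginal in $y$, by \eqref{eq:quad}. We couple them conditionally on $y$. Two trajectories of \eqref{eq:xc} with the same limit position and bounded $c$ satisfy
$$|x_1-x_2|(t)\leq\int_t^\infty\|\nabla w\|_{L^\infty}|x_1-x_2|\,d\tau+Ce^{-t}.$$
Hence their positions, and therefore their velocities $w(t,x_i)+e^{-t}c_i$, differ by $O(e^{-t})$. As $(Y,Y')-(Z,Z')=O(e^{-\lambda t})$ with $\lambda>1$, we get \eqref{eq:main2b}.\qed

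\section{The optimality of the results}\label{s:optimal}

This section contains the proof of Theorem \ref{thm:3}. For the first two items, \eqref{eq:A} ensures that $\int_0^\infty\|X'\|_{L^1_\mu}\,dt<\infty$. So $X(t,\omega)$ has a limit as $t\to\infty$ for almost every $\omega$.

\subsection{The limiting exponent}
There is a ball $\mathcal B$ such that $\int_{\mathcal B}\rho_f(t)\,dx\geq M/2$ for all $t$. The function
$$\psi_t(x,v):=\min_\alpha|v-w^\alpha(t,x)|$$
is Lipschitz uniformly in $t$, and vanishes on the support of $\sum_\alpha\rho^\alpha\otimes\delta_{v=w^\alpha}$. As $f\leq Ce^{3t}$, the mass of $f(t)$ in $\{x\in\mathcal B,\ \psi_t\leq c_1e^{-t}\}$ is at most $CN|\mathcal B|c_1^3$. This is less than $M/4$ if $c_1$ is small. Hence $\int\psi_t\,df(t)\geq c_1Me^{-t}/4$, which proves the first item.

\subsection{One-velocity models}
Let $S(t):=\int|v-u|\,df=\|X''\|_{L^1_\mu}$. For large $t$, the function $|v-u(t,x)|$ is uniformly Lipschitz, so that
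$$S\lesssim W_1(f,\varrho\otimes\delta_{v=\wt u})+\|u-\wt u\|_{L^\infty}.$$
It is thus enough to rule out $S(t)=o(t^{-5/2})$. Suppose that this holds. Then $\|X'(t)\|_{L^1_\mu}\leq\int_t^\infty S\,ds=o(t^{-3/2})$, and therefore
\begin{equation}\label{eq:I}
I(t):=\int\rho_fu\,dx=\int(X'+X'')\,d\mu=o(t^{-3/2}).
\end{equation}
Let us now compute $I(t)$ from the formula
$$u(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}\cP F\,ds-\int_0^te^{(t-s)\Delta}\cP\div(u\otimes u)\,ds.$$
As $u_0$ is integrable and divergence-free, $\wh u_0$ is continuous and vanishes at $0$. So the first term is $o(t^{-3/2})$ in $L^\infty$.

For the second term, note that $\|F\|_{L^1}\leq S$ is integrable on $\R_+$, and that
$$\int_0^\infty\!\!\int F\,dx\,ds=-\int_0^\infty\!\!\int X''\,d\mu\,ds=\int v\,df_0.$$
The kernel of $e^{s\Delta}\cP$ is $s^{-3/2}\cO(x/\sqrt s)$, where $\cO$ is continuous, belongs to $L^2\cap L^\infty$, and satisfies $\cO(0)=\frac23(4\pi)^{-3/2}{\rm Id}$. Since $\rho_f$ is bounded in $L^1\cap L^2$, the times $s\geq t/2$ contribute to $I(t)$ at most
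$$C\int_{t/2}^t\min\bigl((t-s)^{-3/4},(t-s)^{-3/2}\bigr)S(s)\,ds=o(t^{-5/2}).$$
By dominated convergence and the convergence of $X(t)$, the times $s\leq t/2$ contribute
$$t^{-3/2}\Bigl(M\cO(0)\int v\,df_0+o(1)\Bigr).$$

The $L^\infty$ norm of the third term is at most
$$C\int_0^t\min\bigl((t-s)^{-2}E(s),\,(t-s)^{-1/2}\|u(s)\|_{L^\infty}^2\bigr)\,ds.$$
Let $t\in[\tau,2\tau]$ with $\tau$ large. By \eqref{eq:decay}, the times $s\leq t-\tau^{1/6}$ give $O(\tau^{-5/3})$. By \eqref{eq:A}, we have $\int_{\tau/2}^\infty\|u\|_{L^\infty}^2\,ds\lesssim\tau^{-1}$. So the remaining times give $O(\tau^{-23/12})$ after averaging over $t\in[\tau,2\tau]$.

Consequently, the average of $t^{3/2}I(t)$ over $[\tau,2\tau]$ tends to $M\cO(0)\int v\,df_0\neq0$. This contradicts \eqref{eq:I}.

\subsection{The density bound is necessary}
Under the assumptions of the third item, $|v-w(t,x)|\lesssim e^{-\lambda t}$ on the support of $f(t)$, for $t\geq T$. Hence $\rho_f\lesssim e^{3(1-\lambda)t}$. Since $u$ and $w$ are bounded and the mass is conserved,
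$$\|F\|_{L^4}\lesssim\|\rho_f\|_{L^4}\lesssim e^{\frac94(1-\lambda)t}.$$
The kernel of $e^{s\Delta}\cP\div$ has $L^1$ norm $O(s^{-1/2})$, with the usual scaling for its derivatives. Duhamel's formula on $[t-1,t]$ therefore bounds $\|u\|_{C^{3/4}}$ by $Ce^{\frac94(1-\lambda)t}$. Applying it once more, with $\|u\otimes u\|_{C^{3/4}}\lesssim\|u\|_{L^\infty}\|u\|_{C^{3/4}}$, we get
$$\|u(t)\|_{C^{9/8}}\lesssim e^{\frac94(1-\lambda)t},\qquad t\geq T+2.$$
For the same reason, $\wt u$ is bounded in $C^{9/8}$. By interpolation,
$$\|\nabla(u-\wt u)\|_{L^\infty}\lesssim\|u-\wt u\|_{L^\infty}^{1/9}\|u-\wt u\|_{C^{9/8}}^{8/9}\lesssim e^{(2(1-\lambda)-\lambda/9)t},$$
which is integrable since $\lambda>18/19$. So $\int_{T_0}^\infty\|\nabla u\|_{L^\infty}\,dt\leq1/4$ for some $T_0$. Then Lemma \ref{l:flow} and the decomposition \eqref{eq:phases} give
$$\|\rho_f(t)\|_{L^\infty}\leq\Bigl(\frac32\Bigr)^3\int\|f(T_0,\cdot,v)\|_{L^\infty}\,dv<\infty,\qquad t\geq T_0.$$
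On $[0,T_0]$, the density is bounded by the definition of a weak solution.\qed

\end{document}
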